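\documentclass[letterpaper,12pt]{amsart}

\usepackage[margin=1.14in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,booktabs}
\usepackage[colorlinks=true,citecolor=teal,linkcolor=teal,urlcolor=teal]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Cyl}{\operatorname{Cyl}}
\newcommand{\AJ}{\operatorname{AJ}}

\title{Non-isotopic monotone symplectic forms on Fano threefolds}
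\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom

\begin{abstract}
Let $X$ be the blow-up of $\PP^3$ along a smooth intersection of two
cubic surfaces. We construct infinitely many monotone symplectic forms
on $X$ that are cohomologous and deformation equivalent, but pairwise
non-isotopic. The same holds for two other families of Fano threefolds.
Monotone examples were known only in real dimension at least eight, by
work of Smith and Ward, and none exist in dimension four.
Consequently, monotone examples exist exactly in the even dimensions at
least six. The forms arise from loops of symplectic curves in the
blown-down threefold. They are distinguished by the lines in the fibers
of a del Pezzo fibration.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Deformation and isotopy of symplectic forms}

Let $N$ be a closed connected manifold. Two symplectic forms on $N$ are
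\emph{deformation equivalent} if a path of symplectic forms joins them.
They are \emph{isotopic} if the path can be chosen with constant
cohomology class. By Moser's theorem, $\omega$ and $\omega'$ are
isotopic exactly when $\omega'=h^*\omega$ for a diffeomorphism $h$
isotopic to the identity.

Isotopic forms are cohomologous and deformation equivalent. McDuff
\cite{McD87} showed that the converse fails on $S^2\times S^2\times T^2$.
Ordinary Gromov--Witten invariants cannot detect this failure, since
they are constant under deformation. She used instead a Hopf invariant
attached to a loop of holomorphic spheres. The loop comes from the
fundamental group of the torus factor.

\subsection{Monotone forms}

We call a symplectic form $\omega$ \emph{monotone} if
\[
 [\omega]=c_1(TN,\omega)\quad\text{in }H^2(N;\R).
\]
The basic examples are the anticanonical K\"ahler forms on Fano
manifolds.

In dimension four, monotone forms are rigid. A closed monotone
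four-manifold is diffeomorphic to a del Pezzo surface \cite{Liu96,OO96}.
On such a manifold, cohomologous deformation equivalent forms are
isotopic \cite{McD98}.

In higher dimensions, Smith and Ward \cite{SW26} recently found the
first simply connected and monotone counterexamples. They recast
McDuff's invariant as a cohomology class on a space of maps from $S^2$.
They then applied it to the product of $\PP^1$ with a cubic threefold,
which has real dimension eight, and to higher-dimensional analogues.
Their diffeomorphisms rotate the factor $\PP^1$ along a map from the
cubic to $SU(2)$, and so use the third cohomology of the cubic. The
construction has no direct analogue in dimension six, because a del
Pezzo surface has no third cohomology.

These results leave the following case undecided.

\begin{ques}\label{ques:main}
Is there a closed six-manifold with two monotone symplectic forms that
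are cohomologous and deformation equivalent, but not isotopic?
\end{ques}

We show that the answer is yes, already for classical Fano threefolds.

\subsection{Fano threefolds with a del Pezzo fibration}\label{subsec:setup}

Let $(Y,L)$ be one of the pairs in Table~\ref{tab:families}, where
$Q^3\subset\PP^4$ is a smooth quadric. Set
\[
 \lambda=c_1(L),\qquad \kappa=2\lambda-c_1(Y).
\]
Let $F,G\in H^0(Y,L)$ be sections such that $(F,G)$ is transverse to
the zero section of $L\oplus L$. They cut out a smooth connected curve
$\Sigma$ of genus $g$, with canonical class $\kappa|_\Sigma$. The
blow-up of $Y$ along $\Sigma$ is
\begin{equation}\label{eq:X}
 X=\{z_0F+z_1G=0\}\subset\PP^1\times Y.
\end{equation}
Write $\beta:X\to Y$ and $\pr:X\to\PP^1$ for the projections and
$E=\PP^1\times\Sigma$ for the exceptional divisor.

\begin{table}[ht]
\begin{tabular}{@{}ccccccc@{}}
\toprule
$Y$ & $L$ & $2L+K_Y$ & $g$ & $\ell$ & $d=L\cdot\ell$ & family of $X$ in \cite{MM81}\\
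\midrule
$\PP^3$ & $\mathcal O(3)$ & $\mathcal O(2)$ & $10$ & a line & $3$ & 2--4\\
$Q^3$ & $\mathcal O(2)$ & $\mathcal O(1)$ & $5$ & a line & $2$ & 2--7\\
$\PP^1\times\PP^2$ & $\mathcal O(1,2)$ & $\mathcal O(0,1)$ & $3$
 & $\PP^1\times\{\mathrm{pt}\}$ & $1$ & 3--3\\
\bottomrule
\end{tabular}
\medskip
\caption{The three families. The curve $\ell$ is used in
Section~\ref{sec:lines}.}\label{tab:families}
\end{table}

The class
\begin{equation}\label{eq:u}
 u=\pr^*c_1(\mathcal O(1))=\beta^*\lambda-[E]
\end{equation}
satisfies $u^2=0$. By adjunction,
$c_1(X)=u+\beta^*(c_1(Y)-\lambda)$. This class is the restriction of an
ample class on $\PP^1\times Y$. Hence $X$ is a simply connected Fano
threefold.

\begin{thm}\label{thm:main}
Let $X$ be as in \eqref{eq:X}, and let $\omega$ be a K\"ahler form in
the class $c_1(X)$. There are diffeomorphisms $f_1,\dots,f_{2g}$ of
$X$, acting trivially on $H_*(X;\Z)$, such that the forms
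\[
 \omega_k=(f_1^{k_1}\circ\cdots\circ f_{2g}^{k_{2g}})^*\omega,
 \qquad k\in\Z^{2g},
\]
have the following properties.
\begin{enumerate}
\item Each $\omega_k$ is monotone, cohomologous to $\omega$, and
deformation equivalent to $\omega$.
\item If $k\ne k'$, then $\omega_k$ and $\omega_{k'}$ are not isotopic.
\item Let $(P,\omega_P)$ be a closed connected monotone manifold with
$b_1(P)=0$. If $k\ne k'$, then $\omega_k\oplus\omega_P$ and
$\omega_{k'}\oplus\omega_P$ are not isotopic on $X\times P$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:dimensions}
A closed connected $2n$-manifold with cohomologous, deformation
equivalent, non-isotopic monotone forms exists if and only if $n\ge3$.
For each $n\ge3$, some Fano $n$-fold carries infinitely many such
forms. The least second Betti number of an example is two, and it is
attained in dimension six.
\end{cor}

\begin{rmk}
As in \cite{McD87,SW26}, the forms $\omega_k$ are pullbacks of a single
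form. The theorem therefore does not decide whether every monotone
six-manifold is symplectomorphic to a Fano threefold.
\end{rmk}

The proof compares a flexible and a rigid property of one family of
diffeomorphisms. We drag a thin neck of $\Sigma$ around a two-sphere in
$Y$, keeping $\Sigma$ symplectic. Blowing up this loop of curves gives
an $X$-bundle $M$ over the circle. Its monodromy is symplectic when the
exceptional curves have small area, which gives part~(1).

The class $u$ extends to $M$, but its square no longer vanishes there.
If the monodromy preserved the monotone form, the lines in the fibers
of $\pr$ would sweep out a cycle in $M$ contradicting this
non-vanishing. That gives parts~(2) and~(3).

The obstruction is that of McDuff and Smith--Ward, written on the
mapping torus. The new ingredients are the diffeomorphisms and the
formula for their invariant in Proposition~\ref{prop:tau-formula}.

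\subsection{Organization of the paper}
Section~\ref{sec:obstruction} gives the obstruction for a general
monotone manifold. Section~\ref{sec:construction} constructs the
diffeomorphisms and computes their invariants. Section~\ref{sec:lines}
studies the lines on $X$, and Section~\ref{sec:proof} proves
Theorem~\ref{thm:main} and Corollary~\ref{cor:dimensions}.

Cohomology has rational coefficients unless we say otherwise. A sign
$\pm$ depends only on orientation conventions and plays no role.

\section{A Gromov--Witten obstruction}\label{sec:obstruction}

\subsection{The homomorphism \texorpdfstring{$\tau$}{tau}}

Let $N$ be a closed connected oriented manifold with $H^1(N)=0$. Fix
$u\in H^2(N)$ with $u^2=0$. Let $\mathcal T(N)$ be the group of isotopy
classes of diffeomorphisms acting trivially on $H_*(N;\Z)$.

For $f\in\mathcal T(N)$, consider the mapping torus
\[
 M_f=N\times[0,1]\big/\,(x,1)\sim(f(x),0).
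\]
Let $\theta\in H^1(M_f)$ be the pullback of the generator of
$H^1(S^1)$. The Wang sequence breaks into short exact sequences
\begin{equation}\label{eq:wang}
 0\longrightarrow H^{k-1}(N)\longrightarrow H^k(M_f)
 \longrightarrow H^k(N)\longrightarrow0.
\end{equation}
The first map sends $w$ to $\tilde w\,\theta$, where $\tilde w$ is any
extension of $w$ to $M_f$.

Since $H^1(N)=0$, the class $u$ has a unique extension $\tilde u$. The
square $\tilde u^2$ restricts to zero on $N$, so it lies in the image
of the first map.

\begin{defn}
Define $\tau(f)\in H^3(N)$ by
\begin{equation}\label{eq:tau}
 \tilde u^2=\widetilde{\tau(f)}\,\theta.
\end{equation}
\end{defn}

This is an analogue of the Johnson homomorphism. Invariants of this
kind for simply connected manifolds are studied in \cite{KS19,Hai23}.

\begin{lem}\label{lem:homomorphism}
The map $\tau:\mathcal T(N)\to H^3(N)$ is a homomorphism. Let $P$ be
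closed, connected and oriented with $H^1(P)=0$, and use the class
$u\times1$ on $N\times P$. Then $\tau(f\times\id)=\tau(f)\times1$.
\end{lem}

\begin{proof}
Given $f_1,f_2\in\mathcal T(N)$, form the $N$-bundle with these
monodromies over a wedge $B$ of two circles. Its Serre spectral
sequence has two columns and constant coefficients. Thus $u$ extends
uniquely, and the square of the extension lies in
\[
 H^1(B;H^3(N))=\operatorname{Hom}(\pi_1B,H^3(N)).
\]
Pulling back along a loop in $B$ shows that this homomorphism sends the
loop to $\tau$ of its monodromy. This proves the first assertion. The
second follows from $M_{f\times\id}=M_f\times P$.
\end{proof}

\subsection{Vanishing on symplectomorphisms}

Suppose now that $(N,\omega)$ is monotone of dimension $2n$. Let
$A\in H_2(N;\Z)$ satisfy
\begin{equation}\label{eq:A}
 c_1(A)=1,\qquad u(A)=0.
\end{equation}
For an $\omega$-compatible $J$, every nonconstant $J$-holomorphic
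sphere has positive area, and hence $c_1\ge1$. So spheres in class $A$
are simple and cannot bubble.

We use two standard consequences of transversality and Gromov
compactness \cite[Chapters~3 and~5]{MS12}.
\begin{itemize}
\item If $J$ is regular for $A$, the unparametrized spheres in class
$A$ form a closed oriented manifold $\mathcal C$ of dimension $2n-4$.
\item A generic path between two regular structures gives a compact
oriented cobordism between their moduli spaces. The path may be taken
constant near its ends.
\end{itemize}

Let $\pi$ be the universal sphere bundle over $\mathcal C$, with
evaluation map $\ev$. Define
\[
 \Cyl=\pi_*\ev^*:H^k(N)\longrightarrow H^{k-2}(\mathcal C).
\]
The two-point Gromov--Witten invariant in class $A$ is
\begin{equation}\label{eq:pairing}
 \langle w,w'\rangle_A=\int_{\mathcal C}\Cyl(w)\,\Cyl(w'),
 \qquad w\in H^3(N),\quad w'\in H^{2n-3}(N).
\end{equation}

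\begin{prop}\label{prop:obstruction}
If $f\in\mathcal T(N)$ is represented by a symplectomorphism of
$(N,\omega)$, then
\[
 \langle\tau(f),w'\rangle_A=0\qquad\text{for all }w'\in H^{2n-3}(N).
\]
\end{prop}

\begin{proof}
Assume that $f^*\omega=\omega$, and fix a regular $J$. Choose a generic
path of compatible structures from $J$ to $f^*J$, constant near its
ends. Since $f_*A=A$, the map $f$ identifies the two ends of the
resulting cobordism.

We obtain a closed oriented manifold $\mathcal M$ of dimension $2n-3$.
It has a map to $S^1$ with regular fiber $\mathcal C$. It also carries
an oriented sphere bundle $\pi:\mathcal U\to\mathcal M$, with an
evaluation map $\ev:\mathcal U\to M_f$ over $S^1$.

We have $\pi_*\ev^*\tilde u=u(A)=0$. By the Gysin sequence,
$\ev^*\tilde u=\pi^*v$ for some $v\in H^2(\mathcal M)$. Hence
\begin{equation}\label{eq:vanishing}
 \pi_*\ev^*(\tilde u^2)=\pi_*\pi^*(v^2)=0.
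\end{equation}
On the other hand, $\ev^*\theta=\pi^*\theta'$, where
$\theta'\in H^1(\mathcal M)$ is Poincar\'e dual to $\mathcal C$. By
\eqref{eq:tau}, \eqref{eq:vanishing} and the projection formula,
\[
 \bigl(\pi_*\ev^*\widetilde{\tau(f)}\bigr)\,\theta'=0.
\]
Extend $w'$ to a class $\tilde w'$ on $M_f$, using \eqref{eq:wang}.
Multiply the last identity by $\pi_*\ev^*\tilde w'$ and integrate over
$\mathcal M$. The result is $\pm\langle\tau(f),w'\rangle_A=0$.
\end{proof}

\begin{rmk}
The identity $\ev^*\tilde u=\pi^*v$ is a family form of the degree-zero
case of the divisor relations in \cite{LP04}. It is also used in
\cite{SW26}.
\end{rmk}

\section{Construction of the diffeomorphisms}\label{sec:construction}

We return to the setting of Section~\ref{subsec:setup}. Assume in
addition that the surface $W=\{F=0\}$ is smooth. Fix a K\"ahler form
$\omega_Y$ in the class $\lambda$, and let $J$ be the complex structure
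of $Y$.

The bundle $L$ is very ample, and $H^1(W)=0$ by the Lefschetz
hyperplane theorem. We use the following facts from Lefschetz theory
\cite[Chapters~2 and~3]{Voi03}.
\begin{itemize}
\item[(L1)] The vanishing cycles of a Lefschetz pencil in the linear
system of $L|_W$ span $H_1(\Sigma;\Q)$.
\item[(L2)] The monodromy of the smooth members of this linear system
acts irreducibly on $H^1(\Sigma;\Q)$.
\end{itemize}

\subsection{Loops of symplectic curves}

\begin{defn}
A \emph{symplectic loop} is a smooth map $\Psi:\Sigma\times S^1\to Y$,
with $S^1=\R/\Z$, satisfying two conditions.
\begin{enumerate}
\item Each $\Psi_t$ is an embedding, and $\Psi_t^*\omega_Y$ is a
positive area form.
\item For $t$ near $0$, the map $\Psi_t$ is the inclusion of $\Sigma$.
\end{enumerate}
Define $a(\Psi)\in H^1(\Sigma)$ by the K\"unneth decomposition
\begin{equation}\label{eq:a}
 \Psi^*\kappa=\kappa|_\Sigma\times1+a(\Psi)\times\theta,
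\end{equation}
where $\theta$ generates $H^1(S^1)$.
\end{defn}

\begin{prop}\label{prop:loops}
There are symplectic loops $\Psi^1,\dots,\Psi^{2g}$ such that the
classes $a(\Psi^i)$ form a basis of $H^1(\Sigma)$.
\end{prop}

This is an instance of Gromov's flexibility of symplectic embeddings in
codimension four \cite[Section~3.4.2]{Gro86}. We give a direct proof.
Its main point is that a sufficiently thin annulus can follow any path
while remaining symplectic.

For $x\in\C$ and $n\in TY$, write
$x\cdot n=(\operatorname{Re}x)\,n+(\operatorname{Im}x)\,Jn$. Let
$b:(\C,0)\to(Y,p)$ be a holomorphic germ such that $n_0=b'(0)$ is a
unit vector. There is a line $S\subset Y$ through $p$ with
$\kappa\cdot S\ne0$. For $Y=\PP^1\times\PP^2$, take a line in the
$\PP^2$ through $p$.

\begin{lem}\label{lem:frame}
There are a smooth map $c:[0,1]^2\to S$ and a unit vector field
$n(s,t)\in T_{c(s,t)}Y$ with the following properties.
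\begin{enumerate}
\item Near the boundary of the square, $c=p$ and $n=n_0$.
\item The induced map from the two-sphere to $S$ has degree one.
\item We have $\omega_Y(\partial_sc,\,x\cdot n)=0$ for all $x\in\C$.
\end{enumerate}
\end{lem}

\begin{proof}
The orthogonal complement of $TS$ in $TY|_S$ is a complex bundle of
rank two over a two-sphere. It therefore has a unit section $n_1$.

Choose a smaller concentric square. Let $c$ have degree one and be
equal to $p$ outside a compact subset of the interior of that square.
On the smaller square put $n=n_1\circ c$. On the remaining collar, move
$n$ from $n_1(p)$ to $n_0$ through unit vectors of $T_pY$.

On the smaller square, $\partial_sc$ is tangent to $S$. On the collar
it vanishes. This gives~(3).
\end{proof}

Embed $Y$ in some $\R^m$, and let $\Pi$ be a smooth retraction onto $Y$
of a tubular neighborhood. Put
\[
 R(x)=b(x)-p-x\cdot n_0.
\]
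For small $\epsilon,r>0$, set
\[
 \mathbb A=\{x\in\C: re^{-1/\epsilon}\le|x|\le r\},\qquad
 s(x)=1+\epsilon\log(|x|/r)\in[0,1].
\]
Define $\psi_t:\mathbb A\to Y$ by
\begin{equation}\label{eq:psi}
 \psi_t(x)=\Pi\bigl(c(s(x),t)+x\cdot n(s(x),t)+R(x)\bigr).
\end{equation}
Then $\psi_t=b$ near $\partial\mathbb A$, and also for $t$ near $0$
or~$1$.

\begin{lem}\label{lem:tube}
If $\epsilon$ and $r$ are sufficiently small, then $\psi_t^*\omega_Y$
is a positive area form on $\mathbb A$ for every $t$.
\end{lem}

\begin{proof}
Write $x=\rho e^{i\vartheta}$. All implied constants below are
independent of $\epsilon$, $r$, $x$ and $t$.

We have $R=O(\rho^2)$, $dR=O(\rho)$ and $\rho\,\partial_\rho s=\epsilon$.
The derivative of $\Pi$ in \eqref{eq:psi} differs from $d\Pi_c$ by
$O(\rho)$, and $d\Pi_c$ is the identity on $T_cY$. Therefore
\begin{align*}
 \rho\,\partial_\rho\psi_t
 &=\epsilon\,\partial_sc+x\cdot n+O(\epsilon\rho+\rho^2),\\
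 \partial_\vartheta\psi_t&=(ix)\cdot n+O(\rho^2).
\end{align*}
These vectors have sizes $O(\epsilon+\rho)$ and $O(\rho)$.

Extend $\omega_Y$ to the tubular neighborhood as $\Pi^*\omega_Y$. Its
values at $\psi_t(x)$ and at $c$ differ by $O(\rho)$. Hence
\begin{align*}
 \omega_Y(\rho\,\partial_\rho\psi_t,\partial_\vartheta\psi_t)
 &=\epsilon\,\omega_Y(\partial_sc,(ix)\cdot n)
   +\omega_Y(x\cdot n,(ix)\cdot n)+O((\epsilon+\rho)\rho^2)\\
 &=\rho^2\bigl(1+O(\epsilon+\rho)\bigr).
\end{align*}
The second equality uses Lemma~\ref{lem:frame}(3) and $|n|=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loops}]
Take a Lefschetz pencil in the linear system of $L|_W$, and let $p$ be
the node of a singular member. In suitable coordinates $(x,y)$ on $W$
near $p$, the nearby members are
\[
 \Sigma_\delta=\{xy=\delta\}.
\]
Rescale $x$ so that $b(x)=(x,0)$ has unit derivative at $0$. Fix
$\epsilon$ and $r$ as in Lemma~\ref{lem:tube}.

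For small $\delta\ne0$, the map $b_\delta(x)=(x,\delta/x)$ identifies
$\mathbb A$ with an annulus in $\Sigma_\delta$. Its core is the
vanishing cycle $\gamma$. As $\delta\to0$, the maps $b_\delta$ converge
smoothly to $b|_{\mathbb A}$. Define
\begin{equation}\label{eq:psi-delta}
 \psi_t^\delta=\Pi\bigl(c+x\cdot n+R+b_\delta-b\bigr)
 \quad\text{on }\mathbb A.
\end{equation}
This equals $b_\delta$ near $\partial\mathbb A$ and for $t$ near $0$
or~$1$. It therefore extends by the inclusion to a loop of maps
$\Sigma_\delta\to Y$. For small $\delta$ it is $C^1$-close to $\psi_t$
on $\mathbb A$. By Lemma~\ref{lem:tube}, every map in the loop is a
symplectic immersion.

Since $2\cdot2+1<6$, a generic one-parameter family of immersions of a
surface in $Y$ has no double points. A small perturbation, supported
away from $t=0$, thus makes every map an embedding. The maps remain
symplectic, and the homotopy class of the loop is unchanged.

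We compute the class \eqref{eq:a} of this loop, using the unperturbed
maps. Let $\gamma'$ be a closed curve in $\Sigma_\delta$ meeting
$\mathbb A$ in radial segments. We integrate a closed form representing
$\kappa$ over the image of $\gamma'\times S^1$. Outside $\mathbb A$ the
map is independent of $t$, so that part contributes zero.

On each radial segment, multiply the term $x\cdot n+R+b_\delta-b$ in
\eqref{eq:psi-delta} by a parameter decreasing from $1$ to $0$. This
gives a homotopy to $c$. Near the ends of the segment the homotopy is
independent of $t$, so by Stokes' theorem the integral does not change.
Each segment therefore contributes $\pm\kappa\cdot S$, with the sign of
its crossing. It follows that the class of the loop is
\[
 \pm(\kappa\cdot S)\,\operatorname{PD}[\gamma].
\]

Finally, join $\Sigma$ to $\Sigma_\delta$ by a path of smooth members
of the linear system. A trivialization of this path gives a path of
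symplectic embeddings of $\Sigma$. Follow the path, then the loop, then
the path backwards. We obtain a symplectic loop $\Psi$ for which
$a(\Psi)$ is a nonzero multiple of the Poincar\'e dual of the
transported vanishing cycle. By (L1), these classes span $H^1(\Sigma)$.
\end{proof}

\subsection{Blowing up a loop}\label{subsec:blowup}

We next carry out a family version of the symplectic blow-up
\cite{McD84}. We set it up so that one fiber is exactly the complex
manifold $X$.

Let $\Psi$ be a symplectic loop, and put
\[
 Z=\{(\Psi_t(x),t)\}\subset Y\times S^1,\qquad Z\cong\Sigma\times S^1.
\]
Identify the normal bundle $\nu$ of $Z$ with the $\omega_Y$-orthogonal
complement of $T\Sigma$ in $\Psi^*TY$. Give $\nu$ a compatible complex
structure that equals $J$ for $t$ near $0$.

On a neighborhood $U$ of $Z$, choose a complex rank two bundle $V$ and
a section $\sigma$ such that:
\begin{enumerate}
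\item the zero set of $\sigma$ is $Z$, and $d\sigma:\nu\to V|_Z$ is a
complex linear isomorphism;
\item for $t$ near $0$, we have $V=L\oplus L$ and $\sigma=(G,-F)$.
\end{enumerate}
Such a pair exists. Pull $\nu$ back to a tubular neighborhood of $Z$
and take the tautological section. Near $t=0$, extend the isomorphism
$d(G,-F):\nu\to(L\oplus L)|_Z$ to the neighborhood. The two sections
then have the same normal derivative. We patch them by a cutoff in $t$
and shrink $U$.

Define $M$ by gluing
\[
 \{(y,l)\in\PP(V):\sigma(y)\in l\}
\]
to $(Y\times S^1)\setminus Z$ along $U\setminus Z$. Here $\PP(V)$ is
the bundle of lines in $V$. Then $M$ is a closed manifold with a
blow-down map $\beta:M\to Y\times S^1$.

The projection $M\to S^1$ is a submersion. We denote its fibers by
$X_t$, so that $X_0=X$ by \eqref{eq:X}. The exceptional locus
$\mathcal E=\PP(\nu)$ comes with maps
\[
 j:\mathcal E\hookrightarrow M,\qquad q:\mathcal E\to Z.
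\]
Its normal bundle is the tautological line bundle $\mathcal O(-1)$.

Let $f_\Psi$ be the monodromy of $M$. The group $H^*(X;\Z)$ is torsion
free. It is spanned by the classes pulled back from $Y$ and the classes
pushed forward from $E$ after pullback from $\Sigma$. All of these
extend to $M$, because $Z\cong\Sigma\times S^1$. Hence
$f_\Psi\in\mathcal T(X)$.

Let $\omega_{FS}$ be the Fubini--Study form of area one on $\PP^1$. For
$0<\varepsilon<1$, the form
\[
 \Omega_\varepsilon=(1-\varepsilon)\,\beta^*\omega_Y
 +\varepsilon\,\pr^*\omega_{FS}
\]
is K\"ahler on $X$. It gives area $\varepsilon$ to the fibers of
$E\to\Sigma$.

\begin{prop}\label{prop:small}
For all sufficiently small $\varepsilon>0$, the forms
$f_\Psi^*\Omega_\varepsilon$ and $\Omega_\varepsilon$ are isotopic.
\end{prop}

\begin{proof}
Put $\mu=\beta^*\omega_Y$. Let $\eta$ be a closed two-form on $X_t$ that
is positive on each fiber of $q$. We claim that $\mu+\varepsilon\eta$
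is symplectic for small $\varepsilon>0$, uniformly for $(t,\eta)$ in a
compact family.

Trivialize $V$ locally and write $\sigma=(\sigma_1,\sigma_2)$. Complete
$\sigma$ to oriented coordinates $(x,\sigma_1,\sigma_2)$ on $Y$, where
$x$ restricts to an oriented coordinate on $\Psi_t(\Sigma)$. In the
chart $l=[1:m]$, the functions $(x,\sigma_1,m)$ are coordinates on
$X_t$, and
\[
 \beta(x,\sigma_1,m)=(x,\sigma_1,m\sigma_1).
\]
These coordinates orient $X_t$. With this orientation $\mu^3\ge0$, and
the inequality is strict off $\mathcal E$.

At a point $l$ of $\mathcal E$, the kernel of $d\beta$ is the tangent
space to the fiber of $q$. The image of $d\beta$ is $T\Sigma\oplus l$.
This is an $\omega_Y$-orthogonal sum of two positive symplectic planes.
Consequently $\mu^2\wedge\eta>0$ along $\mathcal E$, and hence on a
neighborhood of $\mathcal E$. In the expansion
\[
 (\mu+\varepsilon\eta)^3=\mu^3+3\varepsilon\,\mu^2\wedge\eta+O(\varepsilon^2),
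\]
the second term dominates the error on this neighborhood. Outside it,
the first term dominates the others. This proves the claim.

The complex line bundle on $M$ with first Chern class $-[\mathcal E]$
restricts to $\mathcal O(1)$ on $\mathcal E$. Choose a unitary
connection on it that restricts to a standard one on each fiber of $q$.
Its Chern form is a closed two-form $\eta$ on $M$, in the class
$-[\mathcal E]$, which is positive on these fibers.

By the claim, $\mu+\varepsilon\eta$ is symplectic on every $X_t$.
Trivialize $M$ over $[0,1]$. Since $\mu+\varepsilon\eta$ is closed on
$M$, we obtain a path of cohomologous symplectic forms on $X$. It runs
from $\Omega=(\mu+\varepsilon\eta)|_X$ to $f_\Psi^*\Omega$.

It remains to compare $\Omega$ with $\Omega_\varepsilon$. We have
$\Omega_\varepsilon=\mu+\varepsilon\eta'$, where
$\eta'=\pr^*\omega_{FS}-\beta^*\omega_Y$. By \eqref{eq:u}, the form
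$\eta'$ lies in the class $-[E]$. It is also positive on the fibers of
$E\to\Sigma$. Applying the claim to the segment from $\eta|_X$ to
$\eta'$ shows that $\Omega$ and $\Omega_\varepsilon$ are isotopic.
\end{proof}

\subsection{The invariant of the monodromy}

We use the letters $j$ and $q$ also for the maps $E\to X$ and
$E\to\Sigma$. Since $H^3(Y)=0$, the blow-up formula gives an
isomorphism
\begin{equation}\label{eq:iota}
 \iota=j_*q^*:H^1(\Sigma)\xrightarrow{\ \sim\ }H^3(X),\qquad
 \int_X\iota(a)\,\iota(a')=\pm\int_\Sigma a\,a'.
\end{equation}
Define $\tau$ on $\mathcal T(X)$ using the class $u$ of \eqref{eq:u}.

\begin{prop}\label{prop:tau-formula}
For every symplectic loop $\Psi$,
\[
 \tau(f_\Psi)=\pm\,\iota(a(\Psi)).
\]
\end{prop}

\begin{proof}
The manifold $M$ is the mapping torus of $f_\Psi$. The extension of $u$
to $M$ is $\tilde u=\beta^*\lambda-[\mathcal E]$.

Let $a'\in H^1(\Sigma)$, and regard it as a class on
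$Z\cong\Sigma\times S^1$. The class $j_*q^*a'\in H^3(M)$ extends
$\iota(a')$. By \eqref{eq:tau} and the projection formula,
\begin{equation}\label{eq:tau-pairing}
 \pm\int_X\tau(f_\Psi)\,\iota(a')
 =\int_M\tilde u^2\;j_*q^*a'
 =\int_Zq_*\bigl((j^*\tilde u)^2\bigr)\,a'.
\end{equation}

Put $h=c_1(\mathcal O(1))\in H^2(\mathcal E)$. Then
\[
 j^*\tilde u=q^*\Psi^*\lambda+h,\qquad q_*h=1,\qquad q_*(h^2)=-c_1(\nu).
\]
Moreover, $c_1(\nu)=\Psi^*c_1(Y)-c_1(T\Sigma)$. Hence
\[
 q_*\bigl((j^*\tilde u)^2\bigr)
 =2\Psi^*\lambda-c_1(\nu)
 =\Psi^*\kappa+c_1(T\Sigma)
 =a(\Psi)\times\theta.
\]
The last equality uses \eqref{eq:a} and $\kappa|_\Sigma=-c_1(T\Sigma)$.

The right-hand side of \eqref{eq:tau-pairing} is therefore
$\pm\int_\Sigma a(\Psi)\,a'$. Since $a'$ is arbitrary, the result
follows from \eqref{eq:iota} and Poincar\'e duality.
\end{proof}

\section{Lines in the del Pezzo fibers}\label{sec:lines}

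Let $\ell\subset Y$ and $d$ be as in Table~\ref{tab:families}. In each
case $c_1(Y)\cdot\ell=d+1$. In this section a \emph{line} means a curve
in the class of $\ell$.

By the Lefschetz hyperplane theorem,
$H_2(X;\Z)\cong H_2(\PP^1\times Y;\Z)$. Let $A\in H_2(X;\Z)$ correspond
to $\{\mathrm{pt}\}\times\ell$. Then
\[
 c_1(A)=(d+1)-d=1,\qquad u(A)=0,\qquad E\cdot A=d.
\]
In particular, $A$ satisfies \eqref{eq:A}.

\begin{prop}\label{prop:lines}
For general $(F,G)$, the complex structure of $X$ is regular for $A$,
and the pairing $\langle-,-\rangle_A$ on $H^3(X)$ is nondegenerate.
\end{prop}

The cylinder map for del Pezzo fibrations is classical; see Kanev
\cite{Kan89}. We include a short proof of what we need.

\subsection{Regularity}

Since $Y$ is homogeneous, $H^1(N_{\ell/Y})=0$ for every line $\ell$.
The lines therefore form a smooth projective variety $\mathbb F$ of
dimension $d+1$. The holomorphic spheres in class $A$ are parametrized
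by
\[
 \mathcal C=\{(z,\ell):(z_0F+z_1G)|_\ell=0\}\subset\PP^1\times\mathbb F.
\]

This is the zero locus of a section of the rank $d+1$ bundle with
fibers $\mathcal O(1)_z\otimes H^0(\ell,L|_\ell)$. Restriction from
$H^0(Y,L)$ to $H^0(\ell,L|_\ell)$ is surjective. So the sections given
by the pairs $(F,G)$ generate this bundle. By Bertini's theorem, the
section is transverse for general $(F,G)$, and $\mathcal C$ is then a
smooth projective curve, possibly disconnected.

The curve $\mathcal C$ is not empty. Smooth cubic surfaces and smooth
quartic del Pezzo surfaces contain lines. A divisor
$s_0Q_0+s_1Q_1=0$ in $\PP^1\times\PP^2$ contains the lines over the
common zeros of the conics $Q_0$ and $Q_1$.

For $(z,\ell)\in\mathcal C$ there is an exact sequence
\[
 0\longrightarrow N_{\ell/X}\longrightarrow
 \mathcal O_\ell\oplus N_{\ell/Y}\longrightarrow L|_\ell
 \longrightarrow0.
\]
Transversality says that the map onto $L|_\ell$ is surjective on global
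sections. Hence $H^1(N_{\ell/X})=0$, and so $H^1(\ell,TX|_\ell)=0$.
This is the regularity of the complex structure
\cite[Section~3.3]{MS12}.

\subsection{The cylinder map}

The curve $\Sigma$ is irreducible of positive genus, so it contains no
line. Thus for $(z,\ell)\in\mathcal C$, the curve $\{z\}\times\ell$
meets $E$ in a scheme of length $d$. This scheme is the divisor
$\ell\cap\Sigma$ on $\Sigma$. We obtain morphisms
\[
 \AJ:\mathcal C\longrightarrow\operatorname{Sym}^d\Sigma
 \longrightarrow\operatorname{Pic}^d\Sigma.
\]
For $a\in H^1(\Sigma)$, the class $\Cyl(\iota(a))$ is the trace of $a$
along the divisor $\ev^{-1}(E)$, which has degree $d$ over
$\mathcal C$. Under the identification
$H^1(\operatorname{Pic}^d\Sigma)=H^1(\Sigma)$, this says that
\begin{equation}\label{eq:cyl-aj}
 \Cyl\circ\,\iota=\AJ^*.
\end{equation}

\begin{lem}\label{lem:injective}
For general $(F,G)$, the map $\AJ^*:H^1(\Sigma)\to H^1(\mathcal C)$ is
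injective.
\end{lem}

\begin{proof}
We first show that $\AJ$ is injective on points. The divisor
$\ell\cap\Sigma$ determines $\ell$. For $d\ge2$ it spans $\ell$, and for
$d=1$ there is a unique line through each point of $Y$. The line in
turn determines $z$, because $F$ and $G$ do not both vanish on it.

Next, every effective divisor $D$ of degree $d$ on $\Sigma$ has
$h^0(D)=1$. Indeed, $K_\Sigma$ is the restriction of
$\mathcal O_{\PP^3}(2)$, $\mathcal O_{Q^3}(1)$ or $\mathcal O(0,1)$,
according as $d=3$, $2$ or $1$. In each case every subscheme of length
$d$ imposes independent conditions on the sections of this bundle.
Hence $h^0(K_\Sigma-D)=g-d$, and Riemann--Roch gives $h^0(D)=1$.

Thus $\AJ$ is injective. Since $\mathcal C$ is a nonempty projective
curve, it follows that $\AJ^*\ne0$.

Let $\mathcal B'\subset H^0(Y,L)^{\oplus2}$ be the set of pairs cutting
out $\Sigma$ transversally. Let $\mathcal B\subset\mathcal B'$ be the
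subset where $\mathcal C$ is also cut out transversally. Both sets are
nonempty and Zariski open, so $\pi_1(\mathcal B)\to\pi_1(\mathcal B')$
is surjective. By (L2), the local system $H^1(\Sigma)$ is irreducible
on $\mathcal B'$, and hence on $\mathcal B$. The kernel of $\AJ^*$ is a
proper local subsystem over $\mathcal B$, so it is zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lines}]
Regularity was shown above. Let $a\in H^1(\Sigma;\R)$ be nonzero. Write
$a=\alpha+\bar\alpha$ with $\alpha$ holomorphic, and put
$a'=i\bar\alpha-i\alpha$. By Lemma~\ref{lem:injective}, the holomorphic
form $\alpha_1=\AJ^*\alpha$ is nonzero. By \eqref{eq:pairing} and
\eqref{eq:cyl-aj},
\[
 \langle\iota(a),\iota(a')\rangle_A
 =2i\int_{\mathcal C}\alpha_1\wedge\bar\alpha_1>0.
\]
The pairing is therefore nondegenerate over $\R$, and hence over $\Q$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

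\begin{proof}[Proof of Theorem~\ref{thm:main}]
The transverse pairs $(F,G)$ form a connected set. A fixed K\"ahler
form on $\PP^1\times Y$ restricts to a monotone form on each of the
threefolds \eqref{eq:X}. Also, any two K\"ahler forms in the class
$c_1(X)$ are isotopic. By Moser's theorem, all the symplectic manifolds
$(X,\omega)$ in one family are therefore symplectomorphic. We may
assume that $(F,G)$ is general.

Take the loops of Proposition~\ref{prop:loops}, and set
\[
 f_i=f_{\Psi^i},\qquad
 f^k=f_1^{k_1}\circ\cdots\circ f_{2g}^{k_{2g}}.
\]
By Proposition~\ref{prop:tau-formula}, the classes $\tau(f_i)$ form a
basis of $H^3(X)$. By Lemma~\ref{lem:homomorphism},
\begin{equation}\label{eq:tau-k}
 \tau(f^k)=\sum_ik_i\,\tau(f_i).
\end{equation}

Each $f^k$ acts trivially on cohomology. So $\omega_k$ has the same
cohomology class and first Chern class as $\omega$, and is monotone.

Choose $\varepsilon$ so that Proposition~\ref{prop:small} holds for all
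the $f_i$. The diffeomorphisms preserving the isotopy class of
$\Omega_\varepsilon$ form a group. Hence $(f^k)^*\Omega_\varepsilon$ is
isotopic to $\Omega_\varepsilon$. The segment from $\omega$ to
$\Omega_\varepsilon$ consists of K\"ahler forms, and its pullback by
$f^k$ consists of symplectic forms. We obtain a deformation
\[
 \omega\ \rightsquigarrow\ \Omega_\varepsilon\ \rightsquigarrow\
 (f^k)^*\Omega_\varepsilon\ \rightsquigarrow\ \omega_k.
\]
This proves~(1).

Part~(2) is the case of~(3) in which $P$ is a point. To prove~(3), give
$N=X\times P$ the monotone form $\omega\oplus\omega_P$. We apply
Section~\ref{sec:obstruction} to the classes $u\times1$ and $(A,0)$,
using a product almost complex structure.

A sphere in class $(A,0)$ is constant in $P$, so the moduli space is
$\mathcal C\times P$. The linearized operator is the sum of the
operator for $X$ and the operator $\bar\partial$ on a trivial bundle
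over $\PP^1$. Both are surjective, so the product structure is regular.
Let $\varpi$ be the top class of $P$ with integral one. Then
\begin{equation}\label{eq:product}
 \langle w\times1,\,w'\times\varpi\rangle_{(A,0)}=\langle w,w'\rangle_A,
 \qquad w,w'\in H^3(X).
\end{equation}

Suppose that $\omega_k\oplus\omega_P$ and $\omega_{k'}\oplus\omega_P$
are isotopic. By Moser's theorem, there is a diffeomorphism $h$
isotopic to the identity such that
\[
 (f^k\times\id)\circ h\circ(f^{k'}\times\id)^{-1}
\]
preserves $\omega\oplus\omega_P$. By Lemma~\ref{lem:homomorphism} and
\eqref{eq:tau-k}, its invariant is $w\times1$, where
\[
 w=\sum_i(k_i-k_i')\,\tau(f_i).
\]
Proposition~\ref{prop:obstruction} and \eqref{eq:product} give
$\langle w,w'\rangle_A=0$ for all $w'\in H^3(X)$. By
Proposition~\ref{prop:lines}, $w=0$. Hence $k=k'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dimensions}]
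For $n\ge3$, apply Theorem~\ref{thm:main} with $P=\PP^{n-3}$. The forms
$\omega_k\oplus\omega_P$ are monotone, cohomologous and deformation
equivalent by~(1). They are pairwise non-isotopic by~(3).

For $n=1$, a linear segment joins any two cohomologous area forms. For
$n=2$, the manifold is diffeomorphic to a del Pezzo surface
\cite{Liu96,OO96}, and cohomologous deformation equivalent forms on it
are isotopic \cite{McD98}.

If $b_2=1$, the classes along a deformation are positive multiples of
one another. Rescaling then turns any deformation between cohomologous
forms into an isotopy. On the other hand, the first two families in
Table~\ref{tab:families} have $b_2(X)=2$.
\end{proof}

\appendix
\section{Index of notation}

\begin{center}\small
\begin{tabular}{@{}lll@{}}
\toprule
Symbol & Meaning & Reference\\
\midrule
$Y$, $L$, $\ell$, $d$ & Blown-down threefold, line bundle, line, degree
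 & Table~\ref{tab:families}\\
$\lambda$, $\kappa$ & The classes $c_1(L)$ and $2\lambda-c_1(Y)$
 & Sec.~\ref{subsec:setup}\\
$\Sigma$, $X$, $E$ & Base curve, its blow-up, exceptional divisor
 & \eqref{eq:X}\\
$u$ & Class of a fiber of $\pr:X\to\PP^1$ & \eqref{eq:u}\\
$\tau$ & Invariant of a homologically trivial diffeomorphism
 & \eqref{eq:tau}\\
$\Cyl$, $\langle-,-\rangle_A$ & Cylinder map, two-point invariant
 & \eqref{eq:pairing}\\
$\Psi$, $a(\Psi)$ & Symplectic loop and its class & \eqref{eq:a}\\
$M$, $\mathcal E$, $f_\Psi$ & Blown-up loop, exceptional locus, monodromy
 & Sec.~\ref{subsec:blowup}\\
$\iota$ & The isomorphism $H^1(\Sigma)\to H^3(X)$ & \eqref{eq:iota}\\
\bottomrule
\end{tabular}
\end{center}

\begin{thebibliography}{McD98}

\bibitem[Gro86]{Gro86}
M.~Gromov, \emph{Partial differential relations}, Springer, Berlin, 1986.

\bibitem[Hai23]{Hai23}
R.~Hain, \emph{Mapping class groups of simply connected K\"ahler
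manifolds}, preprint, 2023.

\bibitem[Kan89]{Kan89}
V.~Kanev, \emph{Intermediate Jacobians and Chow groups of threefolds
with a pencil of del Pezzo surfaces}, Ann. Mat. Pura Appl. \textbf{154}
(1989), 13--48.

\bibitem[KS19]{KS19}
M.~Kreck and Y.~Su, \emph{Mapping class group of manifolds which look
like the product of two spheres}, preprint, 2019.

\bibitem[LP04]{LP04}
Y.-P.~Lee and R.~Pandharipande, \emph{A reconstruction theorem in
quantum cohomology and quantum $K$-theory}, Amer. J. Math. \textbf{126}
(2004), 1367--1379.

\bibitem[Liu96]{Liu96}
A.-K.~Liu, \emph{Some new applications of general wall crossing formula,
Gompf's conjecture and its applications}, Math. Res. Lett. \textbf{3}
(1996), 569--585.

\bibitem[McD84]{McD84}
D.~McDuff, \emph{Examples of simply-connected symplectic non-K\"ahlerian
manifolds}, J. Differential Geom. \textbf{20} (1984), 267--277.

\bibitem[McD87]{McD87}
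D.~McDuff, \emph{Examples of symplectic structures}, Invent. Math.
\textbf{89} (1987), 13--36.

\bibitem[McD98]{McD98}
D.~McDuff, \emph{From symplectic deformation to isotopy}, Topics in
symplectic $4$-manifolds (Irvine, CA, 1996), International Press, 1998,
85--99.

\bibitem[MS12]{MS12}
D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic
topology}, 2nd ed., Amer. Math. Soc., Providence, RI, 2012.

\bibitem[MM81]{MM81}
S.~Mori and S.~Mukai, \emph{Classification of Fano $3$-folds with
$B_2\ge2$}, Manuscripta Math. \textbf{36} (1981/82), 147--162.

\bibitem[OO96]{OO96}
H.~Ohta and K.~Ono, \emph{Notes on symplectic $4$-manifolds with
$b_2^+=1$, II}, Internat. J. Math. \textbf{7} (1996), 755--770.

\bibitem[SW26]{SW26}
I.~Smith and A.~Ward, \emph{Mapping-space Gromov--Witten classes and the
Fano variety of lines}, arXiv:2611.05324.

\bibitem[Voi03]{Voi03}
C.~Voisin, \emph{Hodge theory and complex algebraic geometry II},
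Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
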